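\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{definition}{Definition}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Near-optimal bounds for immersions in highly edge connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marx and Wollan proved that for $k\ge4$, a $k$-edge connected graph either immerses a given $n$-vertex graph of maximum degree $k$, or has tree-cut width bounded by some function of $k$ and $n$. We show that this function can be taken to be $kn\log^{O(1)}(kn)$. This is best possible, in $k$ and $n$ simultaneously, up to the polylogarithmic factor. The main step is a theorem on edge-disjoint paths in $4$-edge connected graphs which loses only a polylogarithmic factor and needs no congestion. We also answer a question of Marx and Wollan by showing that their theorem holds for strong immersions in simple graphs.
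\end{abstract}

\section{Introduction}

Graphs in this article are finite and loopless, and may have parallel edges.

\begin{definition}
An \emph{immersion} of $H$ in $G$ consists of an injection $\pi:V(H)\to V(G)$ and pairwise edge-disjoint paths in $G$, one from $\pi(x)$ to $\pi(y)$ for each edge $xy$ of $H$. It is \emph{strong} if no vertex of $\pi(V(H))$ is an internal vertex of one of these paths.
\end{definition}

Wollan \cite{W} introduced tree-cut width, which does for immersions what tree-width does for minors. We recall the definition in Section \ref{sec:tcd}. Our starting point is the following result.

\begin{theorem}[Marx and Wollan \cite{MW}]\label{thm:MW}
There is a function $g$ such that for $k\ge4$, every $k$-edge connected graph of tree-cut width greater than $g(k,n)$ immerses every $n$-vertex graph of maximum degree at most $k$.
\end{theorem}

No explicit $g$ is given in \cite{MW}. The proof uses the case $k=4$, due to Chudnovsky, Dvo\v r\'ak, Klimo\v sov\'a and Seymour \cite{CDKS}, to find a clique minor in the line graph whose order is exponential in $k$. It also depends on the grid theorem, where the exponent is at least two and the best bound at present is six \cite{Haj}. Dvo\v r\'ak and Klimo\v sov\'a \cite{DK} treated graphs containing a vertex with many neighbors, with a bound that is linear in $n$ and exponential in $k$. Liu \cite{Liu} developed the structure theory of $4$-edge connected graphs further. We know of no earlier bound on $g$ which is polynomial in $k$ and $n$.

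In the other direction, let $P_q$ be a path on $q$ vertices with every edge replaced by $q$ parallel edges. This graph is $q$-edge connected and has tree-cut width at least $q$. It immerses no graph all of whose bisections have more than $q$ edges. If we replace every edge of a $4$-regular expander on $n$ vertices by $\lfloor k/4\rfloor$ parallel edges, then every bisection has $\Omega(kn)$ edges. Hence $g(k,n)=\Omega(kn)$ for all $k\ge4$ and all $n$ above an absolute constant. Our main result is that this example is nearly the worst one.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k\ge4$, let $H$ be a graph on $n$ vertices with maximum degree at most $k$, and let $G$ be a $k$-edge connected graph with no immersion of $H$. Then $G$ has a tree-cut decomposition of adhesion at most $kn\log^C(kn)$ in which every torso has at most $(2k+1)n$ vertices. In particular, one can take $g(k,n)=kn\log^{O(1)}(kn)$ in Theorem \ref{thm:MW}.
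\end{theorem}

We expect that the truth is $g(k,n)=\Theta(kn)$, but we have not been able to remove the polylogarithmic factor. The constant $C$ given by our proof is large.

The core of the proof is Theorem \ref{thm:join}, which routes pairs of terminals by edge-disjoint paths in a $4$-edge connected graph with only a polylogarithmic loss. Routing results of this quality were known when each edge may be used twice (Chuzhoy and Li \cite{CL}), when the edge connectivity is polylogarithmic (Rao and Zhou \cite{RZ}), and for $4$-edge connected planar graphs (Kawarabayashi and Kobayashi \cite{KK}). We borrow several ideas from this literature: contracting well-linked clusters \cite{And,Ch}, grouping terminals along a tree \cite{CKS}, and playing the cut-matching game \cite{KRV} in random disjoint subgraphs \cite{RZ}.

Marx and Wollan asked whether Theorem \ref{thm:MW} holds for strong immersions when the host graph is simple. The case $k=4$ is in \cite{DK}. A short argument, using the degree bound of \cite{DK}, gives the general case.

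\begin{theorem}\label{thm:strong}
For every $k\ge4$ there is $c_k$ such that for $n\ge2$, every simple $k$-edge connected graph of tree-cut width at least $c_kn^4\log^Cn$ contains every $n$-vertex graph of maximum degree at most $k$ as a strong immersion.
\end{theorem}

The article is organized as follows. Section \ref{sec:tcd} contains the definitions and the statement of Theorem \ref{thm:join}. In Section \ref{sec:spider} we find the branch vertices of the immersion. Section \ref{sec:models} reduces routing to finding a model of one fixed expander. Section \ref{sec:flat} shows that paths can cross inside a well-linked cluster, and Section \ref{sec:bdeg} uses this to construct the model in graphs of bounded degree. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:strong} in Section \ref{sec:strong}.

We end with notation. For $X\subseteq V(G)$, let $\delta(X)$ be the set of edges with exactly one end in $X$, and let $d(X)=d_G(X)=|\delta(X)|$. We write $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$. To \emph{consolidate} $X$ is to delete the edges inside $X$ and identify $X$ to one vertex. The line graph of $G$ is $L(G)$. A \emph{separation} of $G$ is a pair $(A,B)$ of sets with union $V(G)$ and no edge between $A\setminus B$ and $B\setminus A$; its \emph{order} is $|A\cap B|$. Logarithms are binary, and $\polylog x$ stands for $\log^{O(1)}x$. For tree-width, minors and Menger's theorem, see \cite{D}.

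\section{Tree-cut decompositions and weightings}\label{sec:tcd}

\begin{definition}
A \emph{tree-cut decomposition} of $G$ is a tree $T$ together with disjoint, possibly empty, \emph{bags} $X_t$ $(t\in V(T))$ whose union is $V(G)$. Every edge of $T$ determines an edge cut of $G$, and the \emph{adhesion} is the largest size of such a cut. The \emph{torso} at $t$ is obtained by consolidating, for each component of $T-t$, the union of its bags. For $3$-edge connected $G$, the \emph{width} is the maximum of the adhesion and the orders of the torsos, and the \emph{tree-cut width} is the least width of a decomposition.
\end{definition}

We use weightings to say which side of a cut is the small one.

\begin{definition}
A \emph{weighting} of $G$ is a function $\nu:V(G)\to\mathbb Z_{\ge0}$ with $\nu(V(G))>0$. A set $X$ is \emph{light} if $\nu(X)\le\nu(V(G))/2$. The weighting is \emph{well-linked} if $d(X)\ge\nu(X)$ for every light $X$. A multiset $S$ of vertices is \emph{free} if $d(X)\ge|S\cap X|$ for every light $X$, counting with multiplicity. It is \emph{joinable} if for every partition of $S$ into classes, there are pairwise edge-disjoint connected subgraphs, one containing each class.
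\end{definition}

When we consolidate a set, the new vertex receives its total weight and all of its members of $S$.

\begin{theorem}\label{thm:join}
There is a constant $C_0$ such that for $p\ge4$ the following holds. If $G$ is $4$-edge connected and has a well-linked weighting of total weight at least $p\log^{C_0}p$, then every free multiset of at most $p$ vertices is joinable.
\end{theorem}

We will use three standard facts.

\begin{observation}\label{obs}
\begin{enumerate}
\item[(a)] Sets $X_1,\dots,X_q$ with $d(X_i)\le a$ can be replaced by pairwise disjoint sets $X_i'\subseteq X_i$ with the same union and with $d(X_i')\le a$.
\item[(b)] If every component of $G-E_0$ is light, where $E_0\subseteq E(G)$, then $E_0$ contains a cut with at least a quarter of the total weight on each side.
\item[(c)] A connected graph with maximum degree at most $\Delta$, vertex weights in $[0,y]$ and total weight at least $x>0$ can be partitioned into connected sets with weights in $[x,(\Delta+1)x+y]$.
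\end{enumerate}
\end{observation}

\begin{proof}
For (a), we have $d(X\setminus Y)+d(Y\setminus X)\le d(X)+d(Y)$, so one of any two intersecting sets can be replaced by its difference with the other. For (b), add components in decreasing order of weight until a quarter is reached. For (c), repeatedly remove from a rooted spanning tree a minimal subtree of weight at least $x$ consisting of a vertex and its descendants. Add what is left at the end to the last subtree removed.
\end{proof}

\section{Excluding many spiders}\label{sec:spider}

Call a set $S\subseteq V(G)$ \emph{$k$-free} if $k$ copies of each of its vertices form a free multiset. The vertices of such a set play the part of the bodies of the edge-disjoint spiders in \cite{MW}. The following lemma replaces the packing theorem used there.

\begin{lemma}\label{lem:spider}
Let $G$ be a $k$-edge connected graph with a weighting, and suppose that no set of $n$ vertices is $k$-free. Then $V(G)$ is covered by fewer than $n$ single vertices and at most $2kn$ light sets $X$ with $d(X)<kn$.
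\end{lemma}

\begin{proof}
Let $S$ be a maximal $k$-free set, so $|S|<n$. By maximality, every $v\notin S$ lies in a light set $X$ with
\begin{equation}\label{eq:block}
d(X)\le k|S\cap X|+k-1<kn.
\end{equation}
Take a minimal family of such sets covering $V(G)\setminus S$. We are done unless it has at least $q=2k|S|+1$ members, say $X_1,\dots,X_q$.

Let $I(x)=\{i\le q:x\in X_i\}$, let $U_j=\{x:|I(x)|\ge j\}$, and let $R_i=\{x:I(x)=\{i\}\}$. By minimality $R_i\ne\emptyset$, so $d(R_i)\ge k$. If $d(U_j)<k|S\cap U_j|$ for some $j$, then $U_j$ is not light. In that case $X_1,\dots,X_q$ and $V(G)\setminus U_j$ form the required cover. So assume $d(U_j)\ge k|S\cap U_j|$ for all $j$. We claim that
\[
\sum_i d(X_i)\ \ge\ \sum_i d(R_i)+\sum_{j\ge3}d(U_j).
\]
An edge $xy$ contributes $|I(x)\triangle I(y)|$ to the left side. If neither $I(x)$ nor $I(y)$ is a singleton, it contributes at most $\bigl||I(x)|-|I(y)|\bigr|$ to the right side. If $|I(x)|=1$ and $|I(y)|\ge2$, it contributes $|I(y)|-1$ to the right side. In the remaining cases the two contributions are equal. This proves the claim.

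Put $\sigma=\sum_{s\in S}|I(s)|$. The right side is at least $kq+k(\sigma-2|S|)$, and by \eqref{eq:block} the left side is at most $k\sigma+(k-1)q$. Thus $q\le2k|S|$, a contradiction.
\end{proof}

\section{Minors, edge models, and expanders}\label{sec:models}

Robertson and Seymour \cite{RS} showed that terminals can be linked through a large clique minor. A clique has too many edges for our bound, so we prove a version of their result for a sparse expander.

Fix $p\ge2$. Let $M$ be the least perfect square with $M\ge100p/\eta$, where
\[
\ell=\lceil\log M\rceil,\qquad \eta=1/(100\ell^2),\qquad \lambda=\eta/4 .
\]
Thus $M=O(p\log^2p)$. Take a power, with exponent $O(\log\log M)$, of the transition matrix of the Margulis expander on $M$ vertices (see \cite{HLW}). This gives a symmetric stochastic matrix $P$ with $\polylog M$ nonzero entries in each row, all of whose nontrivial eigenvalues have absolute value at most $\lambda$. Let $F_p$ be the simple graph in which distinct $x,y$ are adjacent when $P(x,y)>0$. Writing $P(X,Y)=\sum_{x\in X,y\in Y}P(x,y)$, the expander mixing lemma says that
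\begin{equation}\label{eq:mix}
\bigl|P(X,Y)-|X||Y|/M\bigr|\le\lambda\sqrt{|X||Y|}.
\end{equation}
In particular, $|X||Y|\le\lambda^2M^2$ if $X$ and $Y$ are disjoint and no edge of $F_p$ joins them.

\begin{theorem}[Haxell \cite{Hax}]\label{thm:hax}
Let $\mathcal H_i$ $(i\in I)$ be finitely many families of nonempty sets of size at most $h$. Suppose that for every nonempty $I'\subseteq I$, no set of at most $2h|I'|$ elements meets all members of $\bigcup_{i\in I'}\mathcal H_i$. Then one can choose pairwise disjoint sets, one from each $\mathcal H_i$.
\end{theorem}

Given a model of an $F_p$ minor in a graph $\Gamma$, call a separation $(A,B)$ \emph{central} if more than $M/2$ branch sets lie in $B\setminus A$. Call it \emph{tight} if it is central and no central separation $(A',B')$ with $A\subseteq A'$ and $B'\subseteq B$ has smaller order. In the next proof, the first case follows \cite{RS}, and the use of random walks follows \cite{BFU}.

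\begin{lemma}\label{lem:vertex}
Let $(A,B)$ be a tight separation of order at most $p$. For every partition of $S=A\cap B$ into classes, $\Gamma[B]$ has vertex-disjoint connected subgraphs, one containing each class.
\end{lemma}

\begin{proof}
We may assume $S\neq\emptyset$, and we use induction on $|B|$. Suppose first that some branch set in $B\setminus A$ contains an edge $e$. If the separation remains tight when $e$ is contracted, we are done by induction. Otherwise $\Gamma$ has a central separation $(A',B')$ of order exactly $|S|$, with $A\subseteq A'$, $B'\subseteq B$, and both ends of $e$ in $S'=A'\cap B'$. It is tight. Also $B'\ne B$, since otherwise $S'=S$. By Menger's theorem and the tightness of $(A,B)$, there are $|S|$ disjoint paths from $S$ to $S'$ in $\Gamma[A'\cap B]$. Transfer the partition to $S'$ along these paths and apply induction to $(A',B')$.

We may therefore assume that the branch sets in $B\setminus A$ are single vertices, and we identify them with the corresponding vertices of $F=F_p$. Let $U_0$ be the set of the other vertices of $F$. At most $p$ branch sets meet $S$, and by \eqref{eq:mix} at most $2\lambda^2M$ lie in $A\setminus B$. So $|U_0|\le p+2\lambda^2M$.

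If $U_0\subseteq U\subseteq V(F)$ and $|U|\le M/4$, then by tightness $\Gamma[B]$ has $|S|$ disjoint paths from $S$ to $V(F)\setminus U$, each meeting $V(F)\setminus U$ only in its end. Start with $U=U_0$ and such a family of paths. Let $T$ be the set of their ends in $V(F)\setminus U$, and let $Y=U\cup T$. As long as some $x\in V(F)\setminus U$ has $P(x,Y)>\eta$, add $x$ to $U$. If $x\in T$, discard its path and restore the size of the family by an augmenting path, which keeps the other members of $T$ as ends.

Each step adds exactly one vertex to $Y$. Let $y_0\le2p+2\lambda^2M$ be the initial size of $Y$, so $2y_0\le\eta M/4$. If there were $y_0$ steps, then at that moment \eqref{eq:mix} would give
\[
\eta y_0<P(Y,Y)\le2y_0\,(2y_0/M+\lambda)\le\eta y_0 .
\]
So the process stops earlier, $|U|\le M/4$ throughout, and at the end
\begin{equation}\label{eq:closed}
P(x,Y)\le\eta\quad\text{for all }x\in V(F)\setminus U.
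\end{equation}

It remains to connect the classes, now carried by $T$, through $V(F)\setminus Y$. Order each class, and call every two consecutive members a \emph{demand}. For a demand $xy$, let $\mathcal H_{xy}$ consist of the nonempty sets $R\subseteq V(F)\setminus Y$ with $|R|\le2\ell$ such that $F[R\cup\{x,y\}]$ is connected. We check the hypothesis of Theorem \ref{thm:hax}. Let $I'$ be a nonempty set of demands and let $Z\subseteq V(F)\setminus Y$ have size at most $4\ell|I'|$.

For each demand in $I'$, run an $\ell$-step random walk with transition matrix $P$ from each of its two vertices. The final vertex of each walk is within total variation distance $\sqrt M\lambda^\ell\le1/8$ of uniform. So we can couple the two walks to end at the same vertex with probability at least $3/4$. By \eqref{eq:closed}, the probability that one of them visits $Y$ after time $0$ is at most $2\ell\eta$.

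For $z\notin Y$, let $f_i(z)$ be the expected number of walks which are at $z$ at time $i$ and avoid $Y$ at times $1,\dots,i$. At most two walks start at each vertex of $T$, so $f_1(z)\le2P(z,T)\le2\eta$. Since $P$ is symmetric and stochastic, $f_i(z)\le2\eta$ for all $i\geq 1$. Hence the expected number of demands whose walks fail to end together, or visit $Y\cup Z$ after time $0$, is at most
\[
(1/4+2\ell\eta)|I'|+2\eta\ell|Z|<|I'|.
\]
So some demand in $I'$ has a set $R$ avoiding $Z$. Theorem \ref{thm:hax} now completes the proof.
\end{proof}

\begin{definition}
An \emph{edge model} of a simple graph $F$ in $G$ is a family $(C_x:x\in V(F))$ of pairwise edge-disjoint connected subgraphs such that $C_x$ and $C_y$ share a vertex whenever $xy\in E(F)$. We allow $C_x$ to be a single vertex, even the same one for several $x$. An edge model of $F_p$ is \emph{anchored} if no vertex of degree less than $p$ is equal to more than $M/2$ of the subgraphs $C_x$.
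\end{definition}

The model in the next lemma may lie anywhere in the graph. This will let us use theorems which give no control over its position.

\begin{lemma}\label{lem:reduce}
Let $\mathcal C$ be a class of weighted graphs which is closed under consolidating light sets. Suppose that every member has an anchored edge model of $F_p$. Then in every member, every free multiset $S$ of at most $p$ vertices is joinable.
\end{lemma}

\begin{proof}
We use induction on the order of $G\in\mathcal C$. Fix a partition of $S$ and an anchored model $(C_x)$. Form $G^+$ by attaching a pendant \emph{terminal edge} at each member of $S$, and a further pendant edge to each $C_x$. With these edges added, the $C_x$ form the branch sets of an $F_p$ minor in $L(G^+)$.

Among the sets $Z\subseteq V(G)$ containing more than $M/2$ of the $C_x$, choose one minimizing $d(Z)+|S\cap Z|$, and take $Z=V(G)$ if possible. Let $B$ be the set of edges of $G^+$ with an end in $Z$. Let $A$ consist of the terminal edges and the edges with an end in $V(G)\setminus Z$. Then $(A,B)$ is a central separation of $L(G^+)$. Its order is $d(Z)+|S\cap Z|\le p$, since $A\cap B$ consists of $\delta(Z)$ and the terminal edges at $Z$.

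This separation is tight. Indeed, let $(A',B')$ be central with $A\subseteq A'$, and let $Z'$ be the set of vertices of $G$ incident with an edge in $B'\setminus A'$. Then $Z'$ contains more than $M/2$ of the $C_x$. Moreover, $A'\cap B'$ contains $\delta(Z')$ and all terminal edges at $Z'$.

If $Z=V(G)$, we are done by Lemma \ref{lem:vertex}. Otherwise $d(Z)<|S\setminus Z|\le p$. As $S$ is free, $V(G)\setminus Z$ is not light, so $Z$ is light. As the model is anchored, $|Z|\ge2$. Consolidate $Z$. Then $S$ remains free, and induction gives edge-disjoint connected subgraphs $D_i$ containing the classes. Partition $A\cap B$ by letting the $i$th class consist of the edges of $\delta(Z)$ used by $D_i$ and the terminal edges at $Z$ of the $i$th class of $S$. The unused edges of $\delta(Z)$ form singleton classes. Lemma \ref{lem:vertex} gives disjoint connected sets of edges within $B$ containing these classes. Add them to the corresponding $D_i$ and delete the pendant edges.
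\end{proof}

\section{Flat walls}\label{sec:flat}

In this section we prove a version of Theorem \ref{thm:join} with a polynomial loss. It applies to induced subgraphs of $4$-edge connected graphs, where the weighting records the missing edges. As in \cite{CDKS}, the underlying point is that four edges at a vertex allow two paths to cross.

We need the following consequence of the polynomial grid theorem of Chekuri and Chuzhoy \cite{CC1} and the flat wall theorem of Kawarabayashi, Thomas and Wollan \cite{KTW}. The paths in it are the inner rows of a flat $(2a+4)$-wall, each running from peg to peg.

\begin{theorem}[\cite{CC1,KTW}]\label{thm:flat}
There is a constant $c$ such that for $M\ge2$ and $a=12288M^{24}$ the following holds. Let $\Gamma$ have no $K_M$ minor and let $\Gamma_0\subseteq\Gamma$ have tree-width at least $M^c$. Then there are a set $A$ of at most $a$ vertices, a separation $(C,D)$ of $\Gamma-A$, and a cyclic order on $C\cap D$ such that:
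\begin{enumerate}
\item $\Gamma_0\cap\Gamma[D]$ contains $2a+2$ disjoint paths, each with both ends in $C\cap D$ and with an internal vertex outside $C$;
\item $\Gamma[D]$ has no two disjoint paths, internally disjoint from $C\cap D$, whose four ends lie in $C\cap D$ and alternate in the cyclic order.
\end{enumerate}
\end{theorem}

We also use the separator theorem of Alon, Seymour and Thomas \cite{AST}: a weighted graph with $N$ vertices and no $K_M$ minor has a set of at most $M^{3/2}\sqrt N$ vertices whose deletion leaves only light components.

\begin{lemma}\label{lem:poly}
There is a constant $c_0$ such that the following holds for $p\ge2$ and $0<\alpha\le1$. Let $J$ have a weighting $\nu$ of total weight $s\ge(p/\alpha)^{c_0}$, such that
\begin{enumerate}
\item[(i)] every vertex is light;
\item[(ii)] $d(X)+\nu(X)\ge4$ for every nonempty $X\subseteq V(J)$;
\item[(iii)] every cut with weight at least $s/4$ on each side has at least $\alpha s$ edges.
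\end{enumerate}
Then every free multiset of at most $p$ vertices is joinable.
\end{lemma}

\begin{proof}
The hypotheses survive the consolidation of light sets. By Lemma \ref{lem:reduce}, it suffices to find an anchored edge model of $F_p$. A $K_M$ minor in $J$ or in $L(J)$ gives one, so suppose that there is neither. In particular, $J$ has maximum degree less than $M$.

Call $X$ \emph{weak} if it is light and $d(X)\le3$. By Observation \ref{obs}(a), and after passing to components, the union of all weak sets has a partition $\mathcal W$ into connected weak sets. By (ii), $|\mathcal W|\le s$. Let $J_0$ be obtained from $J$ by deleting this union.

\begin{claim}
$L(J_0)$ has tree-width less than $M^c$.
\end{claim}

\begin{proof}
Otherwise, apply Theorem \ref{thm:flat} to $\Gamma=L(J)$ and $\Gamma_0=L(J_0)$. On the $i$th path, take an internal vertex $e_i\notin C$ and a neighbor $e_i'$ of it. These are edges of $J_0$ with a common end $v_i$. Splitting the path between $e_i$ and $e_i'$ gives two \emph{halves}, each running from $\delta(v_i)$ to $C\cap D$.

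The set $\delta(v_i)\setminus A$ is a clique of $\Gamma$ containing $e_i$, so it lies in $D$. Four disjoint paths in $\Gamma[D]$ from this clique to $C\cap D$ could be paired up so as to contradict the second conclusion of Theorem \ref{thm:flat}. So some set $Y_i$ of at most three vertices of $\Gamma$ meets all such paths. It then meets all paths in $\Gamma-A$ from $\delta(v_i)$ to $C\cap D$.

Let $X_i$ be the vertex set of the component of $J-(A\cup Y_i)$ containing $v_i$. Then $d_{J-A}(X_i)\le3$. If $v_j\in X_i$ for some $j\ne i$, then $Y_i$ meets all four halves of the $i$th and $j$th paths, which is impossible. So by Observation \ref{obs}(a), applied in $J-A$, we can shrink the $X_i$ to disjoint sets with $v_i\in X_i$ and $d_{J-A}(X_i)\le3$. At least two of these $2a+2$ sets contain no end of an edge in $A$, and one of those two is light. It is then a weak set containing a vertex of $J_0$, a contradiction.
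\end{proof}

Replacing each edge by its two ends, we get a tree decomposition of $J_0$ with bags of size at most $b=M^{O(1)}$. At most $4s$ vertices of $J_0$ have positive weight or a neighbor outside $J_0$. Mark a bag containing each of them, root the tree, and close the set of marked bags under least common ancestors. The union $Y$ of the marked bags has at most $8sb$ vertices. Each component of $J_0-Y$ has weight zero and has at most $2b$ neighbors, all in $Y$. By (ii) it has at least one neighbor, so there are at most $M|Y|$ such components.

Contract each of these components and each member of $\mathcal W$. The resulting minor of $J$ has $sM^{O(1)}$ vertices, all light, and maximum degree $M^{O(1)}$. By the separator theorem, we can delete $M^{O(1)}\sqrt s$ of its edges so that all components are light. Observation \ref{obs}(b) and (iii) give $\alpha s\le M^{O(1)}\sqrt s$. This is false if $c_0$ is large enough.
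\end{proof}

We will apply the lemma to terminals which are not free, but lie in disjoint connected sets of large weight.

\begin{lemma}\label{lem:ports}
There is a constant $c_1$ such that the following holds for $p\ge2$, $0<\alpha\le1$ and $g\ge p/\alpha$. Let $J$ have a weighting $\nu\le10$ of total weight $s\ge g^{c_1}$. Suppose that $d(X)+\nu(X)\ge4$ for all nonempty $X$, and $d(X)\ge\alpha\nu(X)$ for all light $X$. Let $V(J)$ be partitioned into connected \emph{groups} of weight at least $g$. Let a multiset $U$ of at most $p$ vertices be partitioned into classes so that each group meets at most one class. Then there are pairwise edge-disjoint connected subgraphs, one containing each class.
\end{lemma}

\begin{proof}
Among the sets $X$ with $\nu(X)<g$, choose one minimizing $d(X)+|U\setminus X|$. Comparison with $\emptyset$ shows that the minimum is at most $p$. Let $J'=J-X$. For each edge of $\delta(X)$, add one to the weight of its end in $J'$, and add a copy of this end to $U\setminus X$. Call the results $\nu'$ and $U'$. The total weight $s'$ of $\nu'$ lies between $s-g$ and $s+p$.

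We claim that $U'$ is free in $(J',\nu')$. Suppose $X'$ is light there and $d_{J'}(X')<|U'\cap X'|$. Then $X\cup X'$ gives a smaller value than $X$, and in particular $d_J(X\cup X')<p$. So one side of this cut has $\nu$-weight less than $p/\alpha\le g$. The complement of $X\cup X'$ has $\nu$-weight at least $s'/2-p>g$. Thus $\nu(X\cup X')<g$, contrary to the choice of $X$.

A cut of $J'$ with $\nu'$-weight at least $s'/4$ on each side has $\nu$-weight at least $s/5$ on each side. It therefore has at least $\alpha s/5-p\ge\alpha s'/10$ edges. So for large $c_1$, Lemma \ref{lem:poly} applies to $J'$ with $\alpha/10$, and $U'$ is joinable in $J'$.

If an edge of $\delta(X)$ lies inside a group meeting some class, add the corresponding member of $U'$ to that class. Make the other new members of $U'$ singleton classes, and join the classes in $J'$. Finally, for each group $Y$ meeting a class, add to the subgraph for that class all edges of $J[Y]$ with an end in $X$. Since $Y$ is connected and $\nu(X)<g$, every component of $J[Y\cap X]$ is incident with an edge of $J[Y]$ in $\delta(X)$. So the subgraphs are connected and contain the original classes.
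\end{proof}

\section{Bounded degree}\label{sec:bdeg}

Call an edge model \emph{proper} if one can choose distinct vertices, one from each of its subgraphs. This section is devoted to the following theorem.

\begin{theorem}\label{thm:model}
There is a constant $c_2$ such that for all large $w$ the following holds. Every $4$-edge connected graph of maximum degree at most $5$ and tree-width at least $w$ has a proper edge model of every simple graph $F$ with $|V(F)|+|E(F)|\le w/\log^{c_2}w$.
\end{theorem}

We will use the following four results. A graph is an \emph{$\alpha$-expander} if $d(X)\ge\alpha|X|$ whenever $X$ contains at most half of the vertices.

\begin{theorem}[Chekuri and Chuzhoy \cite{CC2}]\label{thm:sparse}
A graph of tree-width at least $w$ has a topological minor with $O(w^4)$ vertices and tree-width at least $w/\polylog w$.
\end{theorem}

\begin{theorem}[Karger and Stein \cite{KS}]\label{thm:cuts}
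For every positive integer $j$, an $h$-edge connected graph on $N$ vertices has at most $N^{2j}$ cuts with at most $jh$ edges.
\end{theorem}

\begin{theorem}[Khandekar, Rao and Vazirani \cite{KRV}]\label{thm:game}
Let $Q$ be a set of even size. In each round of a game, the first player splits $Q$ into two halves, and the second player chooses a perfect matching between them. The first player can ensure that after $O(\log^2|Q|)$ rounds, the union of the matchings, with multiplicities, is a $\frac12$-expander.
\end{theorem}

\begin{theorem}[Chuzhoy and Nimavat \cite{CN}]\label{thm:CN}
There is a constant $c_3$ such that for $0<\alpha<1$, every simple $\alpha$-expander with $N$ vertices and maximum degree at most $\Delta$ contains as a minor every simple graph $F$ with $|V(F)|+|E(F)|\le\frac{N}{c_3\log N}(\alpha/\Delta)^{c_3}$.
\end{theorem}

Our argument takes union bounds over the whole graph, so we first make the graph small.

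\begin{lemma}\label{lem:size}
A graph $G$ as in Theorem \ref{thm:model} immerses a $4$-edge connected graph of maximum degree at most $5$, with at most $5w^5$ vertices, which has a well-linked weighting $\mu\le5$ of total weight $W\ge w/\polylog w$.
\end{lemma}

\begin{proof}
A graph of tree-width $t$ has a set of at least $t/4$ vertices whose indicator function is well-linked \cite{Reed}. Let $W$ be the size of such a set in the topological minor from Theorem \ref{thm:sparse}. Consider the $4$-edge connected graphs $G'$ of maximum degree at most $5$ which are immersed in $G$ and have
\begin{itemize}
\item a set $R$ of at most $w^5$ vertices, and a weighting $\mu\le5$ of total weight $W$ supported on $R$;
\item a family $\mathcal P$ of edge-disjoint paths with ends in $R$, such that for every light $X$, at least $\mu(X)$ of these paths have exactly one end in $X$.
\end{itemize}
The graph $G$ itself qualifies. Choose $G'$ with as few edges as possible. Clearly $\mu$ is well-linked, and it suffices to show that $|V(G')|\le5|R|$.

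Suppose there is a light set $X$ with $|X|\ge2$ and $d(X)\le5$, and take a minimal one. Some $v\in X$ has degree at least $d(X)$; when $d(X)=5$, this holds by parity. By minimality, every $X'$ with $v\in X'\subseteq X$ has $d(X')\ge d(X)$. So there are $d(X)$ edge-disjoint paths from $v$ to $V(G')\setminus X$, and consolidating $X$ gives a graph immersed in $G'$. Put the new vertex in $R$ if $X$ meets $R$. Discard the paths of $\mathcal P$ with both ends in $X$ and shorten the others. Since $\mu(X)\le d(X)\le5$, this contradicts the choice of $G'$. Hence every cut with at most five edges has a single vertex on one side.

Suppose $v\notin R$ has degree four. Pair up its edges consistently with $\mathcal P$, replace each pair by one edge, and delete $v$ and any loops. Consider a cut $(X,Y)$ of the new graph. If $v$ had at least three edges to $X$, the cut has size $d_{G'}(X\cup\{v\})\ge4$, and similarly for $Y$. Otherwise $v$ had two edges to each side. We may assume $|X|\ge2$, and then the cut has size at least $d_{G'}(X)-2\ge4$. This again contradicts the choice of $G'$.

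So every $v\notin R$ has degree five, and by parity it is incident with an edge $vu$ not used by $\mathcal P$. If $u$ had degree five, this edge would lie in no cut of size four and could be deleted. So $u$ has degree four and lies in $R$. It follows that $|V(G')|\le5|R|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Proper edge models lift through immersions. So let $G$, $\mu$ and $W$ be as in the conclusion of Lemma \ref{lem:size}, and let $N=|V(G)|$. Put $\tau=\lceil\log w\rceil$, so that $\log N=O(\tau)$, and set
\[
r=\tau^5,\quad \theta=\tau^{-20},\quad \gamma=\tau^{-22},\quad g=\tau^{30},\quad K=\tau^{80+30c_1},\quad \Lambda=K^2 .
\]
Let $\rho=1/(2r+1)$ and $\epsilon=(1+\gamma)\Lambda^\gamma-1$. For large $w$ we have $\rho\ge\tau^{-6}$ and $\epsilon\le\tau^{-21}$. We use the Chernoff bound in this form: a sum of independent variables in $[0,y]$, with mean at least $m$, is below $m/2$ with probability at most $e^{-m/8y}$.

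The plan is to color $G$ so that each of $r$ colors retains the connectivity of $G$ up to a polylogarithmic factor. Clusters in which paths can cross will be shared by all the colors.

\medskip\noindent\textbf{Nodes.}
Let $\partial(X)=d(X)+\mu(X)$, so that $\partial(X)\le2d(X)$ for light $X$. Among the partitions of $V(G)$ into sets $u$ with $\partial(u)\le\Lambda$, choose one minimizing $\sum_u\partial(u)^{1+\gamma}$. Call its parts \emph{nodes}, and call an edge between distinct nodes a \emph{link}. A node $u$ is \emph{small} if $\partial(u)<K$, \emph{large} if $\partial(u)\ge K$, and \emph{huge} if $\partial(u)\ge\Lambda/2$. For a union $X$ of nodes, let $e(X)$ be the number of links inside $X$, and let $\vol(X)=\sum_{u\subseteq X}\partial(u)=\partial(X)+2e(X)$. For a node $u$ and $v\in u$, let $\nu_u(v)$ be $\mu(v)$ plus the number of links at $v$. Thus $\nu_u\le10$ is a weighting of $G[u]$ of total weight $\partial(u)$.

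\begin{claim}\label{cl:nodes}
\begin{enumerate}
\item[(a)] If $X$ is a union of nodes with $\partial(X)\le\Lambda$, then $\vol(X)\le(1+\epsilon)\partial(X)$, and so $2e(X)\le\epsilon\vol(X)$.
\item[(b)] If $u$ and $u'$ are distinct nodes, neither of them huge, then $e(u,u')\le\epsilon\,\partial(u)$.
\item[(c)] Every partition $(Z_1,Z_2)$ of a node $u$ has $e(Z_1,Z_2)\ge\frac\gamma6\min_i\nu_u(Z_i)$. In particular, $G[u]$ is connected.
\end{enumerate}
\end{claim}

\begin{proof}
Let $f(x)=x^{1+\gamma}$. Merging $X$ into one node does not decrease the sum, so $\vol(X)\le f(\partial(X))\le\Lambda^\gamma\partial(X)$. This proves (a).

For (b), let $x=\partial(u)$, $x'=\partial(u')$ and $e=e(u,u')$. Comparing with the merged node gives $f(x)+f(x')\le f(x'+x-2e)$. So $x>2e$. As $f'\le1+\epsilon$ on $[0,\Lambda]$, we get $x\le(1+\epsilon)(x-2e)$, and (b) follows.

For (c), let $x_i=\nu_u(Z_i)$ with $x_1\le x_2$, and let $x=x_1+x_2$. Suppose $e=e(Z_1,Z_2)<\gamma x_1/6$. Then $x_1+e\le2x/3$ and $x_2+e\le x$, so we may split the node. Hence
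\[
x^{1+\gamma}\le(x_1+e)(2x/3)^\gamma+(x_2+e)x^\gamma .
\]
Since $(2/3)^\gamma\le1-\gamma/3$, this gives $2e\ge\gamma x_1/3$, a contradiction. Finally, every component of $G[u]$ is incident with a link, so there is only one.
\end{proof}

\noindent\textbf{Elements.}
By Observation \ref{obs}(c), partition each large node $u$ into connected \emph{groups} with $\nu_u$-weight between $g$ and $7g$. By Claim \ref{cl:nodes}(c) and the $4$-edge connectivity of $G$, Lemma \ref{lem:ports} applies to $(G[u],\nu_u)$ and these groups, with $p=2r$ and $\alpha=\gamma/6$.

We now define a partition of $V(G)$ into \emph{elements}. Initially the elements are the groups and the small nodes. Suppose a small node $u$, not yet absorbed, has more than $\theta\,\partial(u)$ links to an element containing a group of a huge node. Then we \emph{absorb} $u$ into that element. Repeat this as long as possible. Call the small nodes which are never absorbed \emph{loose}.

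The union $X$ of the nodes absorbed into one element always satisfies $\vol(X)\le14g/\theta$. Indeed, if this holds before a step, then $\vol(X)\le\Lambda$ after it. Claim \ref{cl:nodes}(a) then gives
\[
\theta\vol(X)\le7g+e(X)\le7g+\epsilon\vol(X),
\]
and the bound follows as $\epsilon\le\theta/2$. Thus an element containing a group is incident with at most $21g/\theta\le\theta K$ links, and every element is incident with at most $K$ links.

Call a node \emph{ordinary} if it is loose, or is large but not huge. We have the following property.
\begin{quote}
$(*)$ If $u$ is an ordinary node and $Y\ne u$ is an element, then at most $\theta\,\partial(u)$ links in $\delta(u)$ have an end in $Y$.
\end{quote}
For large $u$, this follows from the last paragraph if $Y$ contains a group, and from Claim \ref{cl:nodes}(b) otherwise. For loose $u$, it follows from the stopping rule if $Y$ contains a group of a huge node, and from Claim \ref{cl:nodes}(b) otherwise.

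\medskip\noindent\textbf{Colors.}
Give each element, and hence its vertices, an independent uniformly random label from $\{0\}\cup(\{1,\dots,r\}\times\{1,2\})$. The labels $(c,1)$ and $(c,2)$ have \emph{color} $c$. A link is \emph{$c$-open} if both of its ends have color $c$. A node is \emph{$c$-usable} if it is large, or is small and has color $c$.

\begin{claim}\label{cl:regions}
With probability $1-o(1)$ as $w\to\infty$, for every color $c$ the nodes can be partitioned into \emph{$c$-regions} such that:
\begin{enumerate}
\item[(a)] every region has volume at most $\Lambda^3$;
\item[(b)] in each region, the $c$-usable nodes and the $c$-open links between them form a connected graph;
\item[(c)] every loose node labeled $0$ has a link whose other end is labeled $(c,1)$ and lies in the same region;
\item[(d)] for every union $X$ of regions, at least $d(X)/\Lambda$ links in $\delta(X)$ are $c$-open.
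\end{enumerate}
\end{claim}

\begin{proof}
Fix $c$. We first expose only the set of elements labeled $(c,1)$. Call a link \emph{basic} if both ends have this label. Every node is light, so $d(u)\ge\partial(u)/2$.

By $(*)$ and the Chernoff bound, a loose node $u$ has at least $\rho\,\partial(u)/4$ links whose other end is labeled $(c,1)$, except with probability $e^{-\rho/16\theta}$. For a large ordinary node $u$, expose first the groups of $u$ and then the other elements. In the same way, $u$ has at least $\rho^2\partial(u)/8$ basic links, except with probability $2e^{-\rho^2/32\theta}$. As $\rho^2/\theta\ge\tau^8$, we may assume that these statements hold for all ordinary nodes and all colors.

Let $B_c$ be the graph formed by the large nodes, the small nodes labeled $(c,1)$, and the basic links. Every component $X$ of $B_c$ has volume at least $\Lambda/2$. This is clear if $X$ contains a huge node. Otherwise $X$ contains no absorbed node, because an absorbed node labeled $(c,1)$ is joined to its huge node by basic links within its element. So all nodes of $X$ are ordinary, and $2e(X)\ge\rho^2\vol(X)/8>\epsilon\vol(X)$. By Claim \ref{cl:nodes}(a), $\vol(X)\ge\partial(X)>\Lambda$.

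By Observation \ref{obs}(c), partition $B_c$ into connected \emph{cells} of volume between $\Lambda/2$ and $\Lambda^2$. For each loose node outside $B_c$, choose a link whose other end is labeled $(c,1)$, and attach the node to the cell containing that end. Attach each absorbed node outside $B_c$ to the cell containing its huge node. A region is a cell together with the nodes attached to it. Its volume is at most $\Lambda^2+2\Lambda^2K\le\Lambda^3$. Whatever the remaining labels are, (b) and (c) hold.

Let $X$ be a nonempty light union of regions. Either $\partial(X)>\Lambda$, or $\partial(X)\ge\vol(X)/2\ge\Lambda/4$ by Claim \ref{cl:nodes}(a). So consolidating the regions gives a graph with edge connectivity at least $\Lambda/8$. Consider a cut of this graph with $x$ links, where $j\Lambda/8\le x<(j+1)\Lambda/8$ and $j\geq1$. Greedily choose $x/2K$ of its links so that no element is incident with two of them.

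Now expose the remaining labels. The chosen links are $c$-open independently, each with probability at least $\rho^2$. So at least $\rho^2x/4K\ge x/\Lambda$ of them are $c$-open, except with probability $e^{-j\rho^2K/128}$. By Theorem \ref{thm:cuts}, there are at most $N^{2j+2}$ such cuts. Summing over $j$ and $c$ proves (d).
\end{proof}

\noindent\textbf{Hubs.}
The \emph{extension} of a large or loose node is the node together with all nodes absorbed into its groups. The extensions are connected, they partition $V(G)$, and each has $\mu$-weight at most $\Lambda^2$. A \emph{candidate} is a large node, or a loose node labeled $0$, whose extension has positive $\mu$-weight. By the Chernoff bound, there are at least $W/\Lambda^3$ candidates with probability $1-o(1)$. Fix a labeling which has this property and satisfies Claim \ref{cl:regions}.

Let $O_c$ be the graph whose vertices are the $c$-regions and whose edges are the $c$-open links between them. It is connected by Claim \ref{cl:regions}(d). Put $\kappa=\lceil3\log N\rceil$.

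\begin{claim}\label{cl:hubs}
There is a set $Q$ of candidates, of even size at least $W/\Lambda^8$, with the following property. For every color $c$ and all disjoint $A,B\subseteq Q$ with $|A|=|B|$, there are at least $|A|/\kappa$ vertex-disjoint paths in $O_c$ from regions containing a member of $A$ to regions containing a member of $B$.
\end{claim}

\begin{proof}
A light union $X$ of regions contains at most $\mu(X)+d(X)\le2d(X)$ candidates, since the extension of each either lies in $X$ or contains an edge of $\delta(X)$. For a set $Y$ of $j\ge1$ vertices of $O_c$, let $U(Y)$ be the union of the regions in $Y$ and all light components of $O_c-Y$. All $c$-open links leaving these components end in $Y$. By Claim \ref{cl:regions}(a) and (d), the number of candidates in $U(Y)$ is at most
\[
j\Lambda^3+2\Lambda\cdot j\Lambda^3\le3j\Lambda^4 .
\]

Put each candidate in $Q$ independently with probability $1/(3\Lambda^4)$. The number of members of $Q$ in $U(Y)$ is binomial with mean at most $j$. So it exceeds $\kappa j$ with probability at most $2^{-\kappa j}\le N^{-3j}$. Hence we can choose $Q$ so that this happens for no $c$ and $Y$, and $|Q|\ge W/(6\Lambda^7)$. Discard one member if $|Q|$ is odd.

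Given nonempty $A$ and $B$, let $Y$ be a smallest set separating their regions in $O_c$. Then $Y\neq\emptyset$. At most one component of $O_c-Y$ is not light, so $U(Y)$ contains all of $A$ or all of $B$. Thus $|A|\le\kappa|Y|$, and Menger's theorem applies.
\end{proof}

Call the members of $Q$ \emph{hubs}, and play the game of Theorem \ref{thm:game} on $Q$. We answer a bisection as follows. Take an unused color $c$, and apply Claim \ref{cl:hubs} to the hubs which are still unmatched on the two sides. Each path obtained matches one more pair. Repeat with a new color until all hubs are matched. A round takes $O(\kappa\log N)$ colors, so the whole game takes $O(\tau^4)\le r$ colors. Let $R$ be the simple graph underlying the union of the matchings. It has maximum degree $O(\tau^2)$ and is an $\Omega(\tau^{-2})$-expander.

By Claim \ref{cl:regions}(b) and (c), each path chosen in $O_c$ yields a path of nodes and links between the two matched hubs, lying within the same regions. Call this a \emph{route} of color $c$. Its internal nodes are $c$-usable, and every end of each of its links has color $c$, unless that end lies in a loose hub. Routes of the same color share no node. It follows that no two routes share a link, and that a small node which is not a hub lies on at most one route.

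In each small node $u$ which is a hub or lies on a route, we use the connected graph $G[u]$. Now let $u$ be a large node. At most one route of each color visits $u$, so the links of the routes have at most $2r$ ends in $u$. Let the two ends belonging to each route passing through $u$ form one class. If $u$ is a hub, let the ends belonging to all routes terminating at $u$ form one more class. Each group has only one label, so it meets at most one class. Lemma \ref{lem:ports} therefore connects the classes by edge-disjoint subgraphs of $G[u]$.

We now have a connected subgraph inside each hub, and for each route a connected subgraph meeting the subgraphs of its two hubs. All of these are pairwise edge-disjoint. Assigning each route to one of its hubs gives a proper edge model of $R$. Taking unions over branch sets gives a proper edge model of every minor of $R$. Since $|Q|\ge w/\polylog w$, Theorem \ref{thm:CN} completes the proof.
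\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first remove the degree bound and prove the routing theorem.

\begin{proof}[Proof of Theorem \ref{thm:join}]
Let $\nu$ be the weighting and $W$ its total weight. If some vertex $v$ is not light, then every set avoiding $v$ is light. By Menger's theorem, the members of a free multiset then have edge-disjoint paths to $v$, and we are done.

So assume that every vertex is light. This assumption and the hypotheses of the theorem survive the consolidation of light sets. By Lemma \ref{lem:reduce}, it suffices to find an anchored edge model of $F_p$. If some vertex has degree at least $p$, let every $C_x$ be that vertex. We may thus assume that all degrees are less than $p$.

Form $G^*$ by replacing each vertex $v$, of degree $d$, by a $d\times d$ toroidal grid $T_v$. Attach the edges at $v$ to the distinct vertices of the first row. As $\nu(v)\le d$, we can spread the weight of $v$ as unit weights on this row. The graph $G^*$ is $4$-edge connected and has maximum degree at most $5$.

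A cut of $T_v$ which splits the first row into $j$ and $d-j$ vertices has at least $\min(j,d-j)$ edges. Indeed, either it splits every row, or some row lies entirely on one side, and then it splits at least $\min(j,d-j)$ columns. Given a cut of $G^*$ with $x$ edges, move each $T_v$ to the side containing the majority of its first row. This gives a cut of $G$ with at most $x$ edges, and it moves weight at most $x$. So one side of the original cut has weight at most $2x$.

If $G^*$ has tree-width $t$, then some $t+1$ or fewer vertices can be deleted to leave only light components. Observation \ref{obs}(b) now gives $5(t+1)\ge W/8$. Since $F_p$ has at most $p\polylog p$ vertices and edges, Theorem \ref{thm:model} yields a proper edge model $(C_x)$ of $F_p$ in $G^*$, provided that $C_0$ is large. Consolidating the grids turns it into an edge model in $G$.

Suppose that this model is not anchored. Then more than $M/2$ of the $C_x$ lie in a single $T_v$. List the vertices of $T_v$ row by row. Every initial segment of the list has at most $2d+2\le2p$ edges to the rest of $T_v$. As the model is proper, some initial segment contains the chosen vertices of exactly $\lfloor M/4\rfloor$ of these $C_x$. Discard those $C_x$ which use an edge leaving the segment. At least $M/5$ subgraphs remain on each side, and no edge of $F_p$ joins the two families. This contradicts \eqref{eq:mix}.
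\end{proof}

The decomposition is built from the top down, in the manner of the tree-width algorithm in \cite{RS}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p=kn$ and $w=\lceil p\log^{C_0}p\rceil$. We may assume that $w\ge2kn$.

\begin{claim}\label{cl:split}
Every $Z\subseteq V(G)$ with $|Z|\ge2$ and $d(Z)\le w$ has a partition into fewer than $(2k+1)n$ proper subsets, each of which is a single vertex or a set $Z'$ with $d(Z')\le w$.
\end{claim}

\begin{proof}
Choose a weighting $\nu$ of $G$, supported on $Z$ and of total weight $w$, such that each $v\in Z$ has weight at least $|\delta(v)\cap\delta(Z)|$. If some partition $(Z_1,Z_2)$ of $Z$ has $e(Z_1,Z_2)<\min_i\nu(Z_i)$, then $d(Z_i)\le\nu(Z_i)+e(Z_1,Z_2)<w$ for both $i$, and we are done. So we may assume that $\nu$ is well-linked in $G$.

Suppose that some set of $n$ vertices is $k$-free, and map $V(H)$ bijectively onto it. Take a copy of the image of $x$ for each edge at $x$, and pair the copies according to the edges of $H$. This multiset is free, so by Theorem \ref{thm:join} it is joinable. That gives an immersion of $H$, a contradiction.

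Hence Lemma \ref{lem:spider} applies. By Observation \ref{obs}(a), we obtain a partition of $V(G)$ into fewer than $n$ single vertices and at most $2kn$ light sets $X$ with $d(X)<kn$. Restrict this partition to $Z$. For each of the light sets, $Z\cap X\ne Z$ and
\[
d(Z\cap X)\le d(X)+\nu(X)\le2d(X)<2kn\le w. \qedhere
\]
\end{proof}

We may assume $|V(G)|\geq2$. Apply Claim \ref{cl:split} to $V(G)$, and then recursively to every part with at least two vertices. Create a vertex of the tree for each set $Z$ treated in this way. Its bag consists of the parts of $Z$ which are single vertices, and its children are the other parts. The adhesion is at most $w$. Each torso has one vertex for each part and at most one more, so it has at most $(2k+1)n$ vertices.
\end{proof}

\section{Strong immersions in simple graphs}\label{sec:strong}

We use the following degree bound.

\begin{theorem}[Dvo\v r\'ak and Klimo\v sov\'a \cite{DK}]\label{thm:DK}
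For every $k\ge3$ there is an integer $d_k$ with the following property. If a $k$-edge connected graph has a vertex with at least $d_kn$ distinct neighbors, then it contains every $n$-vertex graph of maximum degree at most $k$ as a strong immersion.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Suppose that $G$ is simple and $k$-edge connected, and has no strong immersion of $H$. By Theorem \ref{thm:DK}, its maximum degree is less than $D=d_kn$.

Let $N=(2D+1)n$, and build a graph $H'$ as follows. Take $N$ \emph{special} vertices. To each special vertex $z$ attach $k$ paths, its \emph{arms}, which are disjoint apart from $z$ and have $kN$ edges each. Say that $z$ \emph{owns} the edges of its arms. Join every two arms of distinct special vertices by a new edge, owned by both of them. Do this so that the new edges form a matching which avoids the special vertices. Then $H'$ has maximum degree $k$ and $O(k^2N^2)=O_k(n^4)$ vertices. By Theorem \ref{thm:main}, it suffices to show that $G$ does not immerse $H'$.

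Suppose that $\pi$ is an immersion of $H'$ in $G$. For each special $z$, the vertex $\pi(z)$ is an internal vertex of at most $D/2$ paths of the immersion. Draw an arc from $z$ to every other owner of the corresponding edges of $H'$. All outdegrees are at most $D$, so the underlying graph is $(2D+1)$-colorable. Hence there are $n$ special vertices with no arc between them. Identify these with $V(H)$, and give the edges of $H$ at each vertex distinct arms of that vertex.

For an edge $xy$ of $H$, follow its arm from $x$, cross the edge joining it to its arm at $y$, and follow that arm to $y$. Every edge of this path of $H'$ is owned by $x$ or $y$. So its image is a walk from $\pi(x)$ to $\pi(y)$ which avoids $\pi(z)$ for all other $z\in V(H)$. These walks are pairwise edge-disjoint. Shortening them to paths gives a strong immersion of $H$, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small
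\bibitem{AST} N. Alon, P. Seymour and R. Thomas, A separator theorem for nonplanar graphs, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem{And} M. Andrews, Approximation algorithms for the edge-disjoint paths problem via Raecke decompositions, \emph{FOCS} 2010.
\bibitem{BFU} A. Broder, A. Frieze and E. Upfal, Existence and construction of edge-disjoint paths on expander graphs, \emph{SIAM J. Comput.} 23 (1994).
\bibitem{CC1} C. Chekuri and J. Chuzhoy, Polynomial bounds for the grid-minor theorem, \emph{J. ACM} 63 (2016).
\bibitem{CC2} C. Chekuri and J. Chuzhoy, Degree-3 treewidth sparsifiers, \emph{SODA} 2015; arXiv:1410.1016.
\bibitem{CKS} C. Chekuri, S. Khanna and F. B. Shepherd, Multicommodity flow, well-linked terminals, and routing problems, \emph{STOC} 2005.
\bibitem{CDKS} M. Chudnovsky, Z. Dvo\v r\'ak, T. Klimo\v sov\'a and P. Seymour, Immersion in four-edge-connected graphs, \emph{J. Combin. Theory Ser. B} 116 (2016).
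\bibitem{Ch} J. Chuzhoy, Routing in undirected graphs with constant congestion, \emph{SIAM J. Comput.} 45 (2016).
\bibitem{CL} J. Chuzhoy and S. Li, A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2, \emph{J. ACM} 63 (2016).
\bibitem{CN} J. Chuzhoy and R. Nimavat, Large minors in expanders, arXiv:1901.09349.
\bibitem{D} R. Diestel, \emph{Graph Theory}, 5th edition, Springer, 2017.
\bibitem{DK} Z. Dvo\v r\'ak and T. Klimo\v sov\'a, Strong immersions and maximum degree, \emph{SIAM J. Discrete Math.} 28 (2014).
\bibitem{Haj} M. Hajiaghayi, A polynomial-time sixth-power excluded grid theorem, arXiv:2611.16755.
\bibitem{Hax} P. Haxell, A condition for matchability in hypergraphs, \emph{Graphs Combin.} 11 (1995).
\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson, Expander graphs and their applications, \emph{Bull. Amer. Math. Soc.} 43 (2006).
\bibitem{KS} D. Karger and C. Stein, A new approach to the minimum cut problem, \emph{J. ACM} 43 (1996).
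\bibitem{KK} K. Kawarabayashi and Y. Kobayashi, An $O(\log n)$-approximation algorithm for the disjoint paths problem in Eulerian planar graphs and 4-edge-connected planar graphs, \emph{APPROX} 2010.
\bibitem{KTW} K. Kawarabayashi, R. Thomas and P. Wollan, A new proof of the flat wall theorem, \emph{J. Combin. Theory Ser. B} 129 (2018).
\bibitem{KRV} R. Khandekar, S. Rao and U. Vazirani, Graph partitioning using single commodity flows, \emph{J. ACM} 56 (2009).
\bibitem{Liu} C.-H. Liu, Packing and covering immersions in 4-edge-connected graphs, \emph{J. Combin. Theory Ser. B} 151 (2021).
\bibitem{MW} D. Marx and P. Wollan, Immersions in highly edge connected graphs, \emph{SIAM J. Discrete Math.} 28 (2014); arXiv:1305.1331.
\bibitem{RZ} S. Rao and S. Zhou, Edge disjoint paths in moderately connected graphs, \emph{SIAM J. Comput.} 39 (2010).
\bibitem{Reed} B. Reed, Tree width and tangles: a new connectivity measure and some applications, in \emph{Surveys in Combinatorics 1997}, Cambridge University Press.
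\bibitem{RS} N. Robertson and P. Seymour, Graph minors XIII: the disjoint paths problem, \emph{J. Combin. Theory Ser. B} 63 (1995).
\bibitem{W} P. Wollan, The structure of graphs not admitting a fixed immersion, \emph{J. Combin. Theory Ser. B} 110 (2015).
\end{thebibliography}

\end{document}
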